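# Fractional kinetics in cellular flows: degenerate saddles, no-slip walls and rates of convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hairer, Iyer, Koralov, Novikov and Pajor-Gyulai proved that a tracer in a cellular flow with nondegenerate saddles converges, on intermediate time scales, to a fractional kinetic process of index 1/2. We allow arbitrary isolated analytic singularities on the separatrix. The index is then $1/(1+\gamma)$, where $\gamma$ is the volume exponent of the stream function. We identify the full window of validity, and prove a polynomial error bound in path space and convergence of all moments. We also prove the spreading law predicted by Young, Pumir and Pomeau for convection rolls between no-slip walls.

## 1. Results

Let $H$ be smooth and $\mathbb Z^2$-periodic, let $v=(-\partial_2H,\partial_1H)$, and let
$$d\tilde X=v(\tilde X)\,d\tilde t+\sqrt\varepsilon\,dW^0 .$$
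Put $\delta=\sqrt\varepsilon$ and $X_r=\tilde X_{r/\varepsilon}$. The generator of $X$ is
$$L=\tfrac12\Delta+\delta^{-2}v\cdot\nabla ,$$
and its effective diffusivity is $D=\lim_{r\to\infty}\operatorname{Cov}(X_r)/r$. We assume that the flow is *cellular*: the separatrix $\mathcal S=\{H=0\}\subset\mathbb R^2$ is connected, and the components of its complement, the *cells*, are bounded.

### Previous results

The following results all assume nondegenerate critical points.

* Koralov [K] proved that $\delta D$ converges, after Fannjiang and Papanicolaou [FP] treated symmetric cells.
* For $H=\sin x_1\sin x_2$, Iyer and Novikov [IN] showed that a tracer started on $\mathcal S$ has mean square displacement between $c\sqrt{\tilde t}/|\log\varepsilon|$ and $C\sqrt{\tilde t}$, for $|\log\varepsilon|^2\ll\tilde t\le c/\varepsilon$.
* Hairer, Koralov and Pajor-Gyulai [HKP] found the scaling limit at times $\tilde t\asymp1/\varepsilon$.
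* The strongest result at intermediate times is the main theorem of [HIKNP]. At times $\tilde t\asymp\varepsilon^{\alpha-1}|\log\varepsilon|$, with $0<\alpha<1$, the process $\varepsilon^{(1-\alpha)/4}\tilde X$ converges to a Brownian motion run at the local time of an independent diffusion on a star graph. The convergence holds jointly with that of the projection to the graph. No rate is given, and a footnote there asserts an extension to more general time scales.

For rolls between no-slip walls, Young, Pumir and Pomeau [YPP] predicted that the number of invaded rolls grows like $\tilde t^{1/3}$. I know of no earlier proof of this, and of no earlier result of the type in [HIKNP] with degenerate saddles or with a rate.

### Setting

We replace nondegeneracy by the following hypothesis.

**(H)** Every critical point on $\mathcal S$ is isolated, and near it $H$ is real-analytic in some smooth coordinates.

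By the Morse lemma, (H) holds for nondegenerate saddles. Under (H), $\mathcal S/\mathbb Z^2$ is a finite graph. Its *vertices* are the critical points and its *edges* are orbits of $v$. Let $U_1,\dots,U_n$ be the cells on the torus.

Cells are simply connected, because $\mathcal S$ is connected. So for a small $h_0>0$, the set $U_i\cap\{|H|\le h_0\}$ is an annulus foliated by closed streamlines $\Gamma_i(y)=U_i\cap\{|H|=y\}$. Put
$$T_i(y)=\oint_{\Gamma_i(y)}\frac{dl}{|\nabla H|},\qquad q_i(y)=\oint_{\Gamma_i(y)}|\nabla H|\,dl,\qquad q_i=q_i(0+),$$
and set $T_i(y)=T_i(h_0)$ for $y>h_0$. Let $V(y)$ be the area of $\{|H|<y\}$ on the torus.

Lemma 4 provides $\gamma,\nu\in(0,1]$ and $c_i\ge0$, not all zero, such that one of the following holds for all $i$:
$$T_i(y)=y^{\gamma-1}\big(c_i+O(y^\nu)\big)\qquad\text{or}\qquad T_i(y)=y^{\gamma-1}\big(c_i|\log y|+O(1)\big).\tag{1}$$
Put $\omega(h)=h^\nu$ in the first case and $\omega(h)=1/|\log h|$ in the second. Define
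$$\beta=\frac1{1+\gamma},\qquad p_i=\frac{c_i}{\sum_jc_j},\qquad I=\{i:p_i>0\}.$$

We parametrise the time scale by a level $h\in[\delta,h_0]$, setting
$$t=hV(h),\qquad R^i_s=h^{-1}(|H|1_{U_i})(X_{ts}),\qquad Z_s=\Big((hD)^{-1/2}(X_{ts}-X_0),\ (R^i_s)_{i\in I}\Big).$$

Let $\Upsilon=(\Upsilon^1,\dots,\Upsilon^n)$ be Walsh's Brownian motion [BPY] on the positive coordinate half-axes of $\mathbb R^n$. It starts at $R_0$, and its excursions choose axis $i$ with probability proportional to $q_i$. Normalise its local time $\bar\ell$ at $0$ so that the processes $\Upsilon^i-q_i\bar\ell/2$ are martingales.

Given densities $\mu_i$ on $(0,\infty)$, with $\mu_i(0):=0$, let $(Y,\ell)$ be $(\Upsilon,\bar\ell)$ composed with the right-continuous inverse of
$$u\mapsto\int_0^u\sum_iq_i^{-1}\mu_i(\Upsilon^i_{u'})\,du'.$$
Let $W$ be an independent standard planar Brownian motion. We write $Z^h$ and $Z^0$ for the process $(W(\ell_s),(Y^i_s)_{i\in I})$ obtained, respectively, from
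$$\mu_i^h(y)=\frac{hT_i(hy)}{V(h)}\qquad\text{and}\qquad\mu_i^0(y)=p_i\gamma y^{\gamma-1}.$$

### New results

**Theorem 1.** Assume (H) and fix $s_0,y_0,r_0>0$. There are $c,C>0$ such that the following holds. Let $0<\delta\le h\le h_0$. Let $X_0=x$ satisfy $|H(x)|\le y_0h$ and lie at distance at least $r_0$ from every *degenerate* vertex. Then, in the Prokhorov distance $d$ for the uniform norm on $[0,s_0]$:

**(a)** $d(Z,Z^h)\le C(\delta/h+h)^c$;

**(b)** $d(Z,Z^0)\le C(\delta/h+\omega(h))^c$.

Moreover:

**(c)** $Q=\lim_{\delta\to0}\delta D$ exists and is positive definite.

**Corollary 2.** Let $\delta\to0$ and $\delta\ll h\ll1$, and let $x$ be as above with $H(x)=o(h)$. Then $\sqrt{\delta/h}\,(X_{ts}-x)$ converges in law, and with all moments, to $Q^{1/2}W(\ell_s)$. Here $\ell$ is the inverse of an independent stable subordinator with Laplace exponent $c_*\lambda^\beta$, where
$$c_*=\frac{\Gamma(1-\beta)}{\Gamma(1+\beta)}\sum_i\frac{q_i}2\Big(\frac{2\gamma\beta^2p_i}{q_i}\Big)^\beta .$$
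In particular,
$$\mathbf E|X_t-x|^2\sim\frac{\operatorname{tr}Q}{c_*\Gamma(1+\beta)}\,\frac h\delta .$$
The condition $h\gg\delta$ is sharp: if $h=O(\delta)$, then $\mathbf E\sup_{r\le t}|X_r-x|^2=O(1)$.

**Theorem 3 (rolls).** Let $H=\sin(2\pi x_1)g(x_2)$ on the strip $\mathbb R\times[0,\frac12]$, with normal reflection at the walls. Assume $g$ is smooth, positive inside, and vanishes to order exactly $k\ge2$ at both walls. Then Theorem 1 and Corollary 2 hold for the horizontal displacement, for starting points at distance at least $r_0$ from the walls. The first case of (1) holds with $\gamma=1/k$, so $\beta=k/(k+1)$.

In the original time $\tilde t=t/\varepsilon\ll1/\varepsilon$, these results give the following asymptotics.

| Flow | $\beta$ | Valid for | Variance $\sim$ constant times |
|---|---|---|---|
| nondegenerate saddles | $1/2$ | $\tilde t\gg\log(1/\varepsilon)$ | $\big(\tilde t/\log(1/\varepsilon\tilde t)\big)^{1/2}$ |
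| saddles whose leading term is a product of $k\ge3$ pairwise independent linear forms | $k/(k+2)$ | $\tilde t\gg\varepsilon^{1/k-1/2}$ | $\varepsilon^{\beta-1/2}\,\tilde t^{\beta}$ |
| no-slip rolls ($k=2$ in Theorem 3) | $2/3$ | $\tilde t\gg\varepsilon^{-1/4}$ | $\varepsilon^{1/6}\,\tilde t^{2/3}$ |

The last row is the law of [YPP]. An example of the second row is the triangular flow $H=\sin\pi x_1\sin\pi x_2\sin\pi(x_1+x_2)$, for which $\beta=3/5$.

For nondegenerate saddles, $\gamma=1$, every cell belongs to $I$, and no vertex is excluded. Parts (b) and (c) with $h=\varepsilon^{\alpha/2}$ then give the main theorem of [HIKNP], up to a constant change of time unit. Part (a) adds an approximation whose error is a power of $\varepsilon$. The exponent $c$ is not optimised.

The proof does not follow trajectories through the degenerate saddles. Its main step is to bound the first- and second-order correctors uniformly in $\delta$ (Proposition 10).

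Throughout, constants depend only on $H,s_0,y_0,r_0$, and $\delta$ is small. Norms of periodic functions are taken on the torus.

## 2. Geometry of the flow

We use resolution of singularities in the following form [AGV, Ch. 7]. Near an isolated critical point of a planar analytic function with critical value $0$, there is a finite composition $\Pi$ of point blow-ups after which the function and the Jacobian of $\Pi$ are locally monomials times nonvanishing functions.

**Lemma 4.** For $h_0$ small enough, (1) holds, and so do the following.

1. The curves $\Gamma_i(y)$ and $\mathcal S/\mathbb Z^2$ have bounded length.
2. On $\{0<|H|\le h_0\}$ there is a smooth vector field $\mathcal E$ with $\mathcal E\cdot\nabla H=H$ and $|\mathcal E|+|\operatorname{div}\mathcal E|\le C$.
3. $T_i(y),q_i(y)\ge c$, and $|yT_i'(y)|+|q_i'(y)|\le CT_i(y)$.

*Proof.* Resolve all vertices. Cover $\Pi^{-1}(\mathcal S/\mathbb Z^2)$ by finitely many square charts in which
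$$|H|=|z_1|^{a_1}|z_2|^{a_2},\qquad dx=\phi\,|z_1|^{b_1-1}|z_2|^{b_2-1}dz,\qquad \phi>0\text{ smooth}.$$
Label the variables so that $a_2\ge1$ and $\kappa:=b_1-a_1b_2/a_2\ge0$. Take a subordinate partition of unity whose members $\chi$ are positive at the centres of their charts.

Level curves are monotone in each quadrant, and $\Pi$ is Lipschitz. This gives 1. The push-forward of $\sum\chi\,a_2^{-1}z_2\partial_{z_2}$ gives 2.

Each open quadrant maps into a single cell $U_i$. Its contribution to $T_i(y)$ is
$$a_2^{-1}y^{b_2/a_2-1}\int_0^\infty(\chi\phi)\big(z_1,(yz_1^{-a_1})^{1/a_2}\big)\,z_1^{\kappa-1}\,dz_1 .$$
If $\kappa>0$, the integral converges at a power rate to a positive limit. If $\kappa=0$, it equals $a_1^{-1}(\chi\phi)(0)|\log y|+O(1)$. Summing gives (1) with $\gamma=\min b_2/a_2$.

A regular arc of $\partial U_i$ gives $T_i,q_i\ge c$, and hence $\gamma\le1$. Finally, $yT_i(y)$ and $q_i(y)$ are the fluxes of $\mathcal E$ and $\nabla|H|$ through $\Gamma_i(y)$. The divergence theorem gives the derivative bounds. ∎

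The lemma and the coarea formula give
$$\int_{|H|<y}|\nabla H|^2\le Cy,\qquad |q_i(y)-q_i|\le CV(y),\qquad V(yh)\le C(y+y^{\gamma/2})V(h).\tag{2}$$
For $\mu=\mu^h$ or $\mu^0$, we have, uniformly in $h$,
$$\mu_i(y)+|y\mu_i'(y)|\le C(1+y^{\gamma/2-1}),\qquad \mu_i(y)\ge\frac c{1+y}\ \text{ if } i\in I.\tag{3}$$

**Flow boxes.** Let $\varphi$ be the flow of $v$. For each edge $e$, choose (periodically) a transversal $\Sigma_e(y)$ parametrised by $H=y$, and put $\Phi_e(u,y)=\varphi_u(\Sigma_e(y))$. These coordinates preserve area, and $v=\partial_u$ in them.

Fix a large $l$. For small $h_1\le h_0$, the maps $\Phi_e$ embed $[-l-2,l+2]\times[-h_1,h_1]$ with disjoint images. Define
$$B_b=\bigcup_e\Phi_e([-l,l]\times[-b,b]).$$
A streamline $\Gamma_i(y)$ with $y\le h_1$ passes exactly once through the box of each edge of $U_i$.

**Mollification.** Write $\zeta_\delta=\zeta*J_\delta$, where $J_\delta$ is a standard radial mollifier of radius $\delta$. If $\zeta\in BV_{\rm loc}$ and $v\cdot\nabla\zeta=F$, then, as in [DL],
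$$v\cdot\nabla\zeta_\delta(x)-F_\delta(x)=\int J_\delta(x-z)\,(v(x)-v(z))\cdot\nabla\zeta(dz).$$
Since $v$ is Lipschitz,
$$|\delta^2L\zeta_\delta-F_\delta|(x)+\delta|\nabla\zeta_\delta|(x)\le C\delta^{-1}|\nabla\zeta|\big(\{z:|z-x|\le\delta\}\big).\tag{4}$$
The integral of the right side over the torus is $C\delta\|\nabla\zeta\|_1$.

On $U_i\cap\{|H|\le h_1\}$ consider three weights:
$$w_0=1/T_i(|H|),\qquad w_1=|\nabla H|^2/q_i(|H|),$$
and $w_2$, a fixed smooth probability density in $u\in(-l,l)$ on one box, extended by zero. Each has time integral $1$ around every streamline. All three are set to zero outside $U_i$.

**Lemma 5.** Let $g$ be Lipschitz and supported in $[y_1,y_2]\subset(0,h_1/2]$, with $|g|+|yg'|\le1$. Put $N=1+\log(y_2/y_1)$ and $F=g(|H|)(w_j-w_{j'})$. There is a smooth periodic $\psi$ with
$$\|\psi\|_\infty\le\delta^2,\qquad\|\nabla\psi\|_2^2\le CN\delta^3,\qquad\|L\psi-F\|_1\le CN\delta .$$

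*Proof.* Consider the one-forms
$$\alpha_0=H^{-1}(\mathcal E_1dx_2-\mathcal E_2dx_1),\qquad\alpha_1=v\cdot dx,\qquad\alpha_2=w_2\,du .$$
Their periods $P_j(y)$ on $\Gamma_i(y)$ are $T_i(y)$, $q_i(y)$ and $1$, and $w_j=\alpha_j(v)/P_j$. Cut the annulus along a transversal $\Sigma$. Let $G_j$ be the integral of $\alpha_j$ along streamlines, starting from $\Sigma$. Differentiation in flow coordinates gives
$$|dG_j-\alpha_j|\le|\nabla H|\Big(|\alpha_j(\Sigma')|+\oint_{\Gamma_i(y)}\frac{|d\alpha_j|}{|\nabla H|}\,dl\Big)\quad\text{on }\Gamma_i(y).$$
Integrate over the layer $O=U_i\cap\{y<|H|<2y\}$. Since streamlines have bounded length,
$$\int_O|\nabla G_j|\le C\int_O(|\alpha_j|+|d\alpha_j|)+C\int_{\Sigma\cap O}|\alpha_j|\le CP_j(y).$$
For $j=0$ we used $|\alpha_0|+|d\alpha_0|\le C/y$ and $|O|\le CyT_i(y)$.

Lemma 4 also gives $\int_y^{2y}|P_j'|/P_j\le C$. Hence the angle $\vartheta_j=G_j/P_j\in[0,1]$ satisfies $\int_O|\nabla\vartheta_j|\le C$ off the cut, and likewise $\int_O|\nabla w_j|\le C$.

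The function $\zeta=g(|H|)(\vartheta_j-\vartheta_{j'})$ is continuous across the cut. It satisfies $v\cdot\nabla\zeta=F$, $|\zeta|\le1$ and $\|\nabla\zeta\|_1+\|\nabla F\|_1\le CN$. Take $\psi=\delta^2\zeta_\delta$, and use (4), $|\nabla\zeta_\delta|\le C/\delta$ and $\|F-F_\delta\|_1\le\delta\|\nabla F\|_1$. ∎

## 3. Estimates uniform in the diffusivity

Functions to which $L$ is applied lie in $W^{2,p}_{\rm loc}$ for all $p<\infty$, so Itô's formula holds for them. For bounded periodic $F$ of mean zero, $L\psi=F$ has a periodic solution in this class. For periodic $\psi$, incompressibility gives
$$\|\nabla\psi\|_2^2\le2\,\operatorname{osc}\psi\;\|L\psi\|_1.\tag{5}$$
All statements also hold for the adjoint $L^*$, which corresponds to $-H$.

**Lemma 6.** Let $\psi$ have periodic gradient. For a cell $U\subset\mathbb R^2$, let $\psi_U$ be the mean of $\psi(\Phi_e(u,0))$ over $|u|\le l+2$ and the edges $e$ of $U$. For each such edge and $|y|\le h_1$,
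$$\int_{-l-2}^{l+2}|\psi(\Phi_e(u,y))-\psi_U|\,du\le C\big(\delta\|L\psi\|_1+\sqrt{\delta+|y|}\,\|\nabla\psi\|_2\big).$$

*Proof.* By Cauchy–Schwarz,
$$\int|\psi(\Phi_e(u,y))-\psi(\Phi_e(u,0))|\,du\le C\sqrt{|y|}\,\|\nabla\psi\|_2.\tag{6}$$
Take functions $f_e(u)$ with $|f_e|\le1$ and $\sum_e\int f_e=0$. On the annulus in $U$ there is a Lipschitz function $\Theta$ which depends only on $u$ in each box, has $\partial_u\Theta=f_e$ there, and is constant between boxes.

Say $H>0$ in $U$. Let $\eta$ be a smooth probability density with compact support in $(0,1)$, and put $\zeta=\eta(H/\delta)\Theta$. Then $|\zeta|\le C$ and, by (2), $\|\nabla\zeta\|_2^2\le C/\delta$. Integration by parts gives
$$\frac1\delta\sum_e\iint\psi\,f_e(u)\eta(y/\delta)\,du\,dy=\frac1\delta\int\psi\,v\cdot\nabla\zeta=-\delta\int\zeta L\psi-\frac\delta2\int\nabla\zeta\cdot\nabla\psi .$$
The right side is at most $C(\delta\|L\psi\|_1+\sqrt\delta\|\nabla\psi\|_2)$ in absolute value. Use (6) and take the supremum over $(f_e)$. This proves the case $y=0$, and (6) gives the rest. ∎

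Any two cells are joined by a chain of cells in which neighbours share an edge. So for fixed cells $U,U'$,
$$|\psi_U-\psi_{U'}|\le C\big(\delta\|L\psi\|_1+\sqrt\delta\,\|\nabla\psi\|_2\big).\tag{7}$$

**Lemma 7.** Let $X_0=x=\Phi_e(\bar u,\bar y)\in B_{h_1/2}$ and $1\le N\le c/\delta$. Let $\tau$ be an independent uniform time in $[\delta^2/2,\delta^2]$. The event
$$G=\Big\{\sup_{r\le\tau}|X_r-\varphi_{r/\delta^2}(x)|\le N\delta\Big\}$$
has probability at least $1-C/N^2$. The law of $X_\tau$ restricted to $G$ has density at most $CN/\delta$, and is supported in $\Phi_e\{|u-\bar u|\le2,\ |y-\bar y|\le CN\delta\}$.

*Proof.* The probability bound follows from Gronwall's and Doob's inequalities. Nash's estimate [N] bounds the transition density at time $r$ by $C/r$, uniformly over divergence-free drifts. A given point is within $N\delta$ of $\varphi_{r/\delta^2}(x)$ for at most a fraction $CN\delta$ of the times $r\in[\delta^2/2,\delta^2]$. So the density is at most $C\delta^{-2}N\delta$. ∎

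**Lemma 8.** Let $\delta\le b\le h_1/2$. Suppose that $\psi$ is periodic, $\|L\psi\|_1\le1$, and

1. $|\mathbf E^x\psi(X_r)-\psi(x)|\le b$ for all $x$ and all $r\le\delta^2$;
2. $\operatorname{osc}\psi\le\operatorname{osc}_{B_b}\psi+b$.

Then $\operatorname{osc}\psi\le Cb$.

In particular, $\operatorname{osc}\psi\le Cb$ whenever $L\psi$ is the difference of two probability densities that are supported in $B_b$ and bounded by $b/\delta^2$.

*Proof.* Let $S=\operatorname{osc}\psi$, and let $m=\psi_U$ for some cell $U$. By (5), $\|\nabla\psi\|_2^2\le2S$. Fix $N$ in Lemma 7 so that $\mathbf P(G^c)\le1/4$. For $x\in B_b$, Lemmas 6 and 7 together with (7) give
$$|\psi(x)-m|\le b+\mathbf E^x|\psi(X_\tau)-m|\le b+S/4+C(\delta+\sqrt{bS}).$$
Hypothesis 2 now gives $S\le S/2+Cb+C\sqrt{bS}$, so $S\le Cb$.

For the last assertion, apply this to $\psi/2$. Hypothesis 1 follows from Itô's formula, and hypothesis 2 from the maximum principle. ∎

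**Lemma 9.** There is a constant $N_0\ge1$ such that the hitting time $\sigma_B$ of $B:=B_{N_0\delta}$ satisfies, for all $x$ and $\lambda$,
$$\mathbf P^x\Big(\sup_{r\le\sigma_B}|X_r-x|>\lambda\Big)\le Ce^{-c\lambda}.$$

*Proof.* Put $b=N_0\delta$. In a cell $U$, let $f(x)$ be the probability of leaving $U$ before $\sigma_B$. This function is continuous in $U$, vanishes on $B$, and solves $Lf=0$ elsewhere. We claim that, for $N_0$ large,
$$f\le1/2\quad\text{on }U\cap\{|H|\ge b\}.\tag{8}$$

Suppose not. By the maximum principle, no component of $\{f>1/2\}$ is relatively compact in $U$. So $\{f>1/2\}$ contains a simple arc crossing the annulus $U\cap\{b/2\le|H|\le b\}$. This arc avoids $B$.

Remove one box from the annulus. What remains is a topological rectangle $O$, and the arc separates its upstream end from its downstream end. Take a smooth $\phi$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,1]$. Define $w=\phi(f)$ on the upstream side of the arc, and $w=1$ on the rest of $O$. Then $w$ is smooth, equals $0$ near the upstream end and $1$ near the downstream end, and
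$$|\nabla w|^2+|Lw|\le C|\nabla f|^21_{f>1/4}.$$

Let $\eta=\eta_0(|H|/b)$ with a fixed nonzero $\eta_0\in C_c^\infty(\frac12,1)$. Test $Lf=0$ against $\eta^2(f-\frac14)_+$. The drift term vanishes because $v\cdot\nabla\eta=0$, so
$$\int_{f>1/4}\eta^2|\nabla f|^2\le4\int|\nabla\eta|^2\le C/b.$$
Integrating along streamlines, we get
$$\delta^{-2}b\int\eta_0^2=\delta^{-2}\int_O\eta^2\,v\cdot\nabla w=\int_O\eta^2Lw+\int_O\eta\nabla\eta\cdot\nabla w\le C/b .$$
This forces $N_0^2\le C$, which proves (8) for large $N_0$.

Removing the middle of every edge from $\mathcal S$ leaves a periodic union of disjoint compact stars. For small $b$, the set $\{|H|<b\}\setminus B$ lies in a small neighbourhood of this union, so its components have bounded diameter. The process must therefore reach $B\cup\{|H|\ge b\}$ within a bounded distance. By (8), with probability at least $1/2$ it reaches $B$ within a bounded distance. The strong Markov property finishes the proof. ∎

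Let $\pi$ be the uniform probability density on $B/\mathbb Z^2$. Let $\theta=(\theta_1,\theta_2)$ solve $L\theta=0$, with $\theta(x)-x$ periodic and of mean zero. The classical formula for the effective diffusivity is $D_{jk}=\int\nabla\theta_j\cdot\nabla\theta_k$. Let $\psi_{jk}$ be periodic with
$$L\psi_{jk}=\nabla\theta_j\cdot\nabla\theta_k-D_{jk}\pi .$$

**Proposition 10.** Uniformly in small $\delta$ and in $b\le h_0$,
$$|\theta(x)-x|\le C,\qquad c\,\mathrm{Id}\le\delta D\le C\,\mathrm{Id},\qquad\operatorname{osc}\psi_{jk}\le C,\qquad\int_{|H|>b}|\nabla\theta|^2\le C/b .$$

*Proof.* Let $\Xi$ be equal, on each cell, to the barycentre of that cell. Then $\Xi(x)-x$ is bounded and periodic, $\Xi\in BV_{\rm loc}$ by Lemma 4, and $v\cdot\nabla\Xi=0$. By (4),
$$\|L\Xi_\delta\|_1+\|\nabla\Xi_\delta\|_2^2\le C/\delta .$$

Let $\psi$ be a component of $\theta-\Xi_\delta$. Let $\tau$ be either $\sigma_B$ or a deterministic time at most $\delta^2$. In both cases $\mathbf E^x\sup_{r\le\tau}|X_r-x|^2\le C$. Since $\theta(X)$ is a martingale,
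$$|\mathbf E^x\psi(X_\tau)-\psi(x)|\le\mathbf E^x|\Xi_\delta(X_\tau)-\Xi_\delta(x)|\le C.$$
So Lemma 8 applies to $c\delta\psi$ with $b=N_0\delta$, and gives $\operatorname{osc}\psi\le C$. This proves the first bound. With (5), it also gives $\delta D\le C\,\mathrm{Id}$.

For the lower bound on $D$, apply (7) to $\xi\cdot\theta$, taking for $U'$ the two unit translates of $U$. This gives $|\xi|^2\le C\delta\,\xi\cdot D\xi$.

Next, $\|L\psi_{jk}\|_1\le C/\delta$. For the same times $\tau$,
$$|\mathbf E^x\psi_{jk}(X_\tau)-\psi_{jk}(x)|\le\mathbf E^x|\theta(X_\tau)-\theta(x)|^2+|D_{jk}|\,\mathbf E^x\!\int_0^\tau\pi(X_r)\,dr\le C,$$
because $|D_{jk}|\pi\le C\delta^{-2}$ and $\pi$ vanishes off $B$. Lemma 8 gives $\operatorname{osc}\psi_{jk}\le C$.

Finally, as in [NPR], test $L\theta=0$ against $\eta(|H|/b)^2(\theta-\Xi)$, where $\eta=0$ on $[0,\frac12]$ and $\eta=1$ on $[1,\infty)$. The drift term vanishes, and (2) gives the last bound. ∎

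## 4. Proof of Theorem 1(a) and (b)

The next lemma combines the exponential-martingale proof of Knight's theorem [RY, Ch. V] with a Gaussian completion of the bracket, a device used for example in [EMZ].

**Lemma 11.** Let $M$ (planar) and $M^1,\dots,M^n$ (real) be mutually orthogonal continuous local martingales on $[0,s_0]$. Let $\Lambda$ be continuous, adapted and nondecreasing. All start at $0$. Let $0<\kappa<1\le K$. On an extension of the probability space there are independent standard Brownian motions $W,W^1,\dots,W^n$ with $M^i=W^i(\langle M^i\rangle)$ and
$$\mathbf E\Big[\sup|M-W(\Lambda)|\ ;\ \sup\|\langle M\rangle-\Lambda\,\mathrm{Id}\|<\kappa,\ \Lambda_{s_0}\le K\Big]\le CK\kappa^{1/8}.$$

*Proof.* Stop $M$ and $\Lambda$ when $\|\langle M\rangle-\Lambda\,\mathrm{Id}\|$ reaches $\kappa$. After time $s_0$, continue all the martingales by independent Brownian motions, and continue $\Lambda$ at unit speed. Let $W^i$ be the Dambis–Dubins–Schwarz Brownian motion of $M^i$.

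Put $b=\sqrt\kappa$ and $b'=b+2\kappa$. Cut time into blocks at the moments when $\Lambda$ first reaches $b,2b,\dots$. Let $\Delta_jM$ and $C_j$ be the increments of $M$ and $\langle M\rangle$ on block $j$. Then $0\le b'\mathrm{Id}-C_j\le4\kappa\,\mathrm{Id}$. With independent standard Gaussian vectors $G_j$, set
$$\xi_j=\Delta_jM+(b'\mathrm{Id}-C_j)^{1/2}G_j .$$

Take finitely many vectors $z_j$ and compactly supported step functions $f_i$. The variable
$$\mathcal N=\sum_jz_j\cdot\Delta_jM+\sum_i\int f_i(\langle M^i\rangle)\,dM^i$$
is the terminal value of a martingale with bounded bracket $\langle\mathcal N\rangle=\sum z_j\cdot C_jz_j+\sum\|f_i\|_2^2$. Hence $\mathbf E\exp(\mathrm i\mathcal N+\frac12\langle\mathcal N\rangle)=1$. Integrating out the $G_j$ gives
$$\mathbf E\exp\Big(\mathrm i\sum z_j\cdot\xi_j+\mathrm i\sum\int f_i\,dW^i\Big)=\exp\Big(-\frac{b'}2\sum|z_j|^2-\frac12\sum\|f_i\|_2^2\Big).$$
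So the $\xi_j$ and the $W^i$ are all independent, and $\xi_j\sim N(0,b'\mathrm{Id})$. Put $W(jb')=\xi_1+\dots+\xi_j$, and interpolate by independent Brownian bridges.

On the first $O(K/b)$ blocks there are three errors.

* The maximal partial sum of the added Gaussians has second moment at most $CK\sqrt\kappa$.
* The maximal oscillation of $M$ within a block has fourth moment at most $CK\sqrt\kappa$.
* On block $j$ we have $|jb'-\Lambda|\le CK\sqrt\kappa$, which we combine with the $\frac13$-Hölder continuity of $W$.

Each error has expectation at most $CK\kappa^{1/8}$. ∎

**Conventions.** Put $a=(\delta/h+V(h))^{1/2}$ for part (a), and $a=(\delta/h+V(h)+\omega(h))^{1/2}$ for part (b). It suffices to bound the distance by $Ca^c$, and we may assume that $a$ is small.

Let $K$ be a large parameter with $K\le1/a$. Then $Kh\le C\sqrt h$ and $ah\ge\delta/a$. With constants independent of $K$, we call

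* a number *small* if it is at most $CK^Ca^c$;
* an event *likely* if its complement has probability at most $CK^Ca^c+CK^{-c}$.

Only finitely many such bounds occur. At the end we take $K=a^{-c'}$, with $c'$ so small that all of them are $O(a^{c})$. In particular, small numbers may be assumed to be less than $1$.

### Step 1. An occupation bound

Suppose first that $x$ lies in a small fixed Morse chart at a nondegenerate vertex, and let $\tau'$ be the exit time from the chart. There $H=z_1z_2$, $v\cdot\nabla z_1=Jz_1$ and $v\cdot\nabla z_2=-Jz_2$, with $J\ge c$. With $z=z_1/(N\delta)$ and $N$ a large constant,
$$\delta^2L\log(N^2\delta^2+z_1^2)=\frac{2Jz^2}{1+z^2}+\frac{|\nabla z_1|^2}{N^2}\frac{1-z^2}{(1+z^2)^2}+O(\delta)\ge c .$$
Hence $\mathbf E\tau'\le C\delta^2|\log\delta|$. Since $V(h)\ge ch|\log h|$ in this case, $\mathbf E\tau'\le Ca^2t$.

Also $L(z_1^2-z_2^2)\ge c\delta^{-2}|\nabla H|^2-C$. So $\mathbf E\int_0^{\tau'}|\nabla H|^2(X_r)\,dr\le C\delta^2$, and
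$$\mathbf E\sup_{r\le\tau'}|H(X_r)-H(x)|\le C\delta\le Ca^2h .$$
If $x$ lies in no such chart, put $\tau'=0$.

Choose $l$, depending on $r_0$, so that $X_{\tau'}$ has box coordinate $|u|\le l-2$ whenever $|H(X_{\tau'})|$ is small. Apply Lemma 7 from time $\tau'$, with $N=1/a$. We obtain a stopping time $\tau$ and an event $G$, determined at time $\tau$, with $\mathbf P(G)\ge1-Ca$. On $G$,
$$\tau\le Cat,\qquad\sup_{r\le\tau}|X_r-x|\le C,\qquad\sup_{r\le\tau}|H(X_r)-H(x)|\le Cah.\tag{9}$$
Given $G$, the point $X_\tau$ has a density $\pi_0\le h/\delta^2$ on the torus, supported in $B_{(y_0+1)h}$.

On $G$, let $\sigma$ be the minimum of $ts_0$ and the first time at which $|H(X)|=Kh$. Off $G$, let $\sigma=\tau$. For bounded periodic $F$, write
$$[F]_s=\int_0^{ts}1_{\tau<r<\sigma}F(X_r)\,dr .$$

Solve $-L^*\psi=\pi_0-\pi_1$ with $\min\psi=0$, where $\pi_1$ is the uniform density on $B_{2Kh}\setminus B_{Kh}$. Lemma 8 gives $\psi\le CKh$. The occupation density $g$ of the process started from $\pi_0$ and killed at $|H|=Kh$ solves $-L^*g=\pi_0$ with zero boundary values. By the maximum principle, $g\le\psi$. Therefore
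$$\mathbf E\,[\,|F|\,]_{s_0}\le CKh\|F\|_1.\tag{10}$$
By Itô's formula and Doob's inequality, every periodic $\psi$ then satisfies
$$\mathbf E\sup_s|[L\psi]_s|\le\operatorname{osc}\psi+C\sqrt{Kh}\,\|\nabla\psi\|_2.\tag{11}$$

We write $\xi\approx\xi'$ if it is likely that $G$ holds and $\sup_{s\le\sigma/t}|\xi_s-\xi'_s|$ is small.

Suppose $g$ is Lipschitz and supported in $[ah,4Kh]$, with $|g|+|yg'|\le C/(ah^2)$. Then
$$[g(|H|)w_j]\approx[g(|H|)w_{j'}].\tag{12}$$
Indeed, by Lemma 5, (10) and (11), the expected supremum of the difference is at most $CKh\delta\log(4K/a)/(ah^2)\le CKa\log(4K/a)$.

### Step 2. Local times

Put $\Lambda=h^{-1}[\pi]$. By Tanaka's formula and (9), on $G$ and for $s\le\sigma/t$,
$$(R^i_s-a)_+=R^i_0+M^i_s+\Lambda^i_s+O(a).\tag{13}$$
Here $M^i$ is a martingale with bracket
$$A^i=\big[h^{-2}|\nabla H|^21_{U_i\cap\{|H|>ah\}}\big],$$
and $\Lambda^i$ increases only when $R^i=a$. Both are constant outside $[\tau/t,\sigma/t]$. The drift coming from $\Delta H$ is $O(t/h)=O(a^2)$ and is included in the error. By (2) and (10), $\mathbf EA^i_{s_0}\le CK^2$ and $\mathbf E\Lambda_{s_0}\le CK$.

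Take a smooth convex $\phi$ vanishing on $[0,a]$, such that $\phi''$ is a probability density on $[a,2a]$ with $a|\phi''|+a^2|\phi'''|\le C$. Compare (13) with Itô's formula for $\phi(R^i)$. The two functions of $R^i$ differ by at most $a$. The two martingale terms differ by a martingale of variance at most $CKa$, by (2) and (10). Using also (2) and (12),
$$\Lambda^i\approx\Big[\frac{\phi''(|H|/h)}{2h^2}\,q_i(|H|)\,w_1\Big]\approx\frac{q_i}{2h}[F_i],\qquad F_i=h^{-1}\phi''(|H|/h)\,w_2 .$$

Both $F_i$ and $\pi$ are probability densities supported in $B_{2ah}$ and bounded by $2ah/\delta^2$. So Lemma 8, (5) and (11) give $h^{-1}\mathbf E\sup|[F_i-\pi]|\le C\sqrt{Ka}$. Thus
$$\Lambda^i\approx q_i\Lambda/2.\tag{14}$$

### Step 3. The coupling

By Proposition 10 and (9), $(hD)^{-1/2}(X_{ts}-x)\approx\hat M_s$, where $\hat M$ is the increment of the martingale $(hD)^{-1/2}\theta(X)$ during $[\tau,\sigma]$. Its bracket satisfies
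$$\langle\hat M\rangle-\Lambda\,\mathrm{Id}=h^{-1}D^{-1/2}\big([L\psi_{jk}]\big)_{jk}D^{-1/2}.$$
By Proposition 10, (5) and (11), the expected supremum of this matrix is at most $C\sqrt{K\delta/h}$.

Let $M=\int1_{|H(X)|\le ah}\,d\hat M$. By (10) and the last bound in Proposition 10, $\hat M-M$ has variance at most $CK\delta/(ah)\le CKa$. Hence $M\approx\hat M$ and $\langle M\rangle\approx\Lambda\,\mathrm{Id}$.

The martingales $M,M^1,\dots,M^n$ move on disjoint sets of times, so they are orthogonal. Lemma 11, with $K^2$ in place of $K$, gives independent Brownian motions $W,W^1,\dots,W^n$ such that $M^i=W^i(A^i)$ and
$$(hD)^{-1/2}(X_{ts}-x)\approx W(\Lambda_s).\tag{15}$$

Let $\rho^i=R^i_0+W^i+\lambda^i$ be the Skorokhod reflection of $R^i_0+W^i$ at $0$. The Skorokhod map is Lipschitz, so (13) and (14) give
$$R^i=\rho^i(A^i)+O(a),\qquad\lambda^i(A^i)\approx q_i\Lambda/2.\tag{16}$$

For a Walsh motion $\Upsilon$, the martingales $\Upsilon^i-q_i\bar\ell/2$ are orthogonal, and their brackets are the times spent on the axes. By Knight's theorem and Skorokhod's lemma, the coordinates $\Upsilon^i$, each run on its own clock, are independent reflecting Brownian motions with the same joint law as $(\rho^i)$.

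We may therefore sample $\Upsilon$ from its conditional law given that these motions are our $(\rho^i)$, independently of everything else. Then $\Upsilon$ is independent of $W$. Put
$$S^i(u)=q_i^{-1}\int_0^u\mu_i(\rho^i(u'))\,du'.$$
By construction, there are nondecreasing clocks $\bar A^i$ with
$$Y^i_s=\rho^i(\bar A^i_s),\qquad\lambda^i(\bar A^i_s)=q_i\ell_s/2,\qquad\sum_iS^i(\bar A^i_s)=s.\tag{17}$$

Fix $i\in I$. By (3), the increments of $S^i$ between the times when $\lambda^i$ reaches $1,2,\dots$ dominate positive i.i.d. variables whose law does not depend on $h$. So $\ell_{s_0}$ has exponential tails, uniformly in $h$. Together with Step 2 and Brownian scaling, this shows that the following are likely:

* $\ell_{s_0}\le\sqrt K$, $\ \Lambda_{s_0}\le K^2$, and $A^j_{s_0},\bar A^j_{s_0}\le K^3$ for all $j$;
* on $[0,K^3]$, the processes $W,\rho^j,\lambda^j$ have uniform norms and $\frac13$-Hölder seminorms at most $K^2$.

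On this event, (3) gives, for $i\in I$ and $u,u'\le K^3$,
$$|\rho^i(u)-\rho^i(u')|+|\lambda^i(u)-\lambda^i(u')|\le CK^3|S^i(u)-S^i(u')|^{1/3}.\tag{18}$$
Also, since $\rho^j(u)$ has density at most $Cu^{-1/2}$,
$$\mathbf E\int_0^{K^3}|f(\rho^j(u))|\,du\le CK^{3/2}\|f\|_{L^1(0,\infty)}.\tag{19}$$

### Step 4. Physical time

We claim that
$$\sum_iS^i(A^i_s)\approx s.\tag{20}$$
First let $\mu=\mu^h$. Take a cutoff $0\le\chi\le1$, supported in $[a^{1/3},4K]$ and equal to $1$ on $[2a^{1/3},2K]$, with $|y\chi'|\le C$.

By (3), (16) and (19), inserting $\chi$ in the integral defining $S^i(A^i)$ causes a small error. The function $\chi\mu_i$ has Lipschitz constant at most $Ca^{-2/3}$. So by (16) we may also replace $\rho^i(A^i)$ by $R^i$. Therefore
$$\begin{aligned}S^i(A^i)&\approx q_i^{-1}\int(\chi\mu_i)(R^i)\,dA^i=\Big[t^{-1}\chi(|H|/h)\,T_i(|H|)\,\frac{q_i(|H|)}{q_i}\,w_1\Big]\\&\approx\big[t^{-1}\chi(|H|/h)\,T_i(|H|)\,w_0\big]=\big[t^{-1}\chi(|H|/h)1_{U_i}\big].\end{aligned}$$
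In the second line we removed the factor $q_i(|H|)/q_i$ by (2) and (10), and then applied (12) with $g(y)=h^{-2}(\chi\mu_i)(y/h)$.

By (2) and (10), the expected time lost through the cutoff is at most
$$CKh\,V(2a^{1/3}h)/t\le CKa^{\gamma/6}.$$
Together with (9), this proves (20) for $\mu^h$.

For part (b), (1) gives $\int_0^{2K}|\mu_i^h-\mu_i^0|\le CK^2\omega(h)$. So (19) transfers (20) to $\mu^0$.

### Step 5. Stability of the time change

Put $\Delta_j=S^j(A^j_s)-S^j(\bar A^j_s)$. By (16), (17) and (20), there is a small $\kappa$ such that it is likely that, for all $s\le\sigma/t$ and all $j$,
$$\Big|\sum_j\Delta_j\Big|\le\kappa,\qquad|2\lambda^j(A^j_s)/q_j-\Lambda_s|\le\kappa .$$

Suppose $|\Lambda_s-\ell_s|>\kappa$. Then all the differences $\lambda^j(A^j_s)-\lambda^j(\bar A^j_s)$ have the same strict sign. So the $\Delta_j$ have a common sign, and each $|\Delta_j|\le\kappa$. Using (18) for one $i\in I$, we conclude in all cases that
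$$|\Lambda_s-\ell_s|\le\kappa_1:=\kappa+CK^3\kappa^{1/3}.$$
Hence $W(\Lambda)\approx W(\ell)$.

Put $\kappa_2=\kappa_1^{1/3}$. Mark each excursion of $\rho^j$ higher than $\kappa_2$ by the value of $2\lambda^j/q_j$ during it. The marks form independent Poisson processes of rates $q_j/(2\kappa_2)$. Add one mark at $0$ for the initial incomplete excursion, which exists for at most one $j$.

The probability that two marks in $[0,K]$ are within $4\kappa_1$ of each other is at most $CK\kappa_1/\kappa_2^2$, which is small. Outside this event, for each $s$ there is at most one $j$ such that $\rho^j$ exceeds $\kappa_2$ between $A^j_s$ and $\bar A^j_s$. Indeed, any such $j$ produces a mark within $2\kappa_1$ of $\ell_s$.

For every other $j$,
$$|\Delta_j|\le q_j^{-1}\int_0^{K^3}(\mu_j1_{[0,\kappa_2]})(\rho^j(u))\,du,$$
and by (3) and (19) it is likely that the right side is small. Since $|\sum\Delta_j|\le\kappa$, the remaining $\Delta_j$ is small too. Now (16)–(18) give $R^i\approx Y^i$ for $i\in I$.

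It remains to remove the stopping. We have shown that it is likely that $\lambda^j(A^j_s)\le C\sqrt K$ for all $s\le\sigma/t$. By optional stopping, $\rho^j$ reaches $K/2$ before $\lambda^j$ exceeds $C\sqrt K$ with probability $O(K^{-1/2})$. So, by (16), it is likely that every $R^j$ stays below $K$, and hence that $\sigma=ts_0$.

Choose $K=a^{-c'}$. With (15), we have coupled $Z$ to $Z^h$, or to $Z^0$, within uniform distance $Ca^c$ outside an event of probability $Ca^c$. This proves (a) and (b). ∎

## 5. Proof of Theorem 1(c) and Corollary 2

**The limit of $\delta D$.** We identify the limit through Childress's boundary layer problem [C, NPR]. Fix $\xi\in\mathbb R^2$, and put $\psi=\xi\cdot\theta$ and $G=\xi\cdot\Xi_\delta$.

By Proposition 10, along a subsequence, $\psi(\Phi_e(u,\delta z))$ converges weak-$*$ on compact sets of $(u,z)\in\mathbb R^2$ to a bounded function $f_e$, for each edge $e\subset\mathbb R^2$. Use the coordinate $\varsigma$ along $\mathcal S$ given by $d\varsigma=|\nabla H|\,dl=|\nabla H|^2du$. Each edge becomes a bounded interval, and the edges of a cell join into a circle.

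Test $L\psi=0$ against $\zeta=\eta(H/\delta)\Theta$, for two kinds of pairs $(\eta,\Theta)$:

* $\eta\in C_c^\infty(\mathbb R)$, and $\Theta$ is compactly supported in one edge;
* $\zeta$ is supported in one cell $U$, $\eta$ has compact support not containing $0$, and $\Theta$ is a smooth function on the circle $\partial U$ that is constant near the vertices.

Extend $\Theta$ as in Lemma 6, using boxes of a large half-length $l'$. Then
$$\delta L^*\zeta=\delta^{-1}\big(\tfrac12\eta''|\nabla H|^2\Theta-\eta\,\partial_u\Theta\big)+O(1)\,1_{|H|\le C\delta}.$$
Since streamlines have bounded length, the region outside the boxes contributes at most $C\sup|\nabla H|+o(1)$, with the supremum taken over that part of the layer. This vanishes when $\delta\to0$ and then $l'\to\infty$. Functions constant near the vertices are dense in $W^{1,1}$ of the circle. Therefore
$$\partial_\varsigma f+\tfrac12\partial_z^2f=0$$
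holds on each strip $e\times\mathbb R$, and on the half-cylinder $\partial U\times\{\pm z>0\}$ of each cell. In particular $f$ is smooth on these sets.

The difference $\hat f$ of two subsequential limits is bounded and periodic. Multiply its equation by $\hat f\chi(z/\lambda)$, where $\chi\ge0$ is a cutoff, integrate, and sum over the edges on the torus. The terms at the vertices cancel within each half-cylinder, leaving
$$\sum_e\iint\chi(z/\lambda)\,|\partial_z\hat f|^2\le C/\lambda .$$
So $\hat f$ is independent of $z$, and hence constant. Thus $f$ is unique up to an additive constant.

Since $\psi-G$ is periodic and $L\psi=0$, integration by parts gives
$$\delta\,\xi\cdot D\xi=\delta\int|\nabla G|^2-2\delta\int(\psi-G)L^*G .$$
The right side is unchanged by adding a constant to $\psi$, because $\int L^*G=0$.

By (4) and Proposition 10, the $r$-neighbourhood of the vertices contributes at most $C$ times the length of $\mathcal S$ within distance $r+\delta$ of them. Elsewhere, $G$ is the mollification of a constant jump across a smooth streamline. By the convolution formulas in Section 2, the functions $G$, $\delta^2|\nabla G|^2$ and $\delta^2L^*G$ converge locally uniformly in $(u,z)$. The last two vanish at distance more than $\delta$ from $\mathcal S$.

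The right side therefore converges to a quantity determined by $f$ up to constants, and so independent of the subsequence. Proposition 10 shows that $Q$ is positive definite. ∎

**Proof of Corollary 2.** As the starting point of $Y$ tends to $0$, its hitting time of $0$ tends to $0$ in probability. So convergence in law follows from (b) and (c), with $Y_0=0$.

To identify $\ell$, let $f_i$ be the bounded solution of
$$f_i''=\kappa_iy^{\gamma-1}f_i,\qquad f_i(0)=1,\qquad\kappa_i=2\lambda\gamma p_i/q_i .$$
For $p_i>0$ it is a multiple of $\sqrt y\,K_\beta(2\beta\sqrt{\kappa_i}\,y^{1/(2\beta)})$, where $K_\beta$ is the modified Bessel function. In all cases,
$$-f_i'(0)=\frac{\Gamma(1-\beta)}{\Gamma(1+\beta)}(\beta^2\kappa_i)^\beta .$$
Let $f$ equal $f_i$ on axis $i$. By the Itô–Tanaka formula for $\Upsilon$, the process $\exp(-\lambda s+c_*\lambda^\beta\ell_s)f(Y_s)$ is a local martingale. Optional stopping at inverse local times gives the Laplace exponent $c_*\lambda^\beta$. Hence $\mathbf E\ell_1=1/(c_*\Gamma(1+\beta))$.

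For the moments, suppose $\delta/h+h$ is below a sufficiently small constant. Combine Lemma 9, part (a) for starting points in $B$, and the uniform tail bound on $\ell_1$. This gives
$$\sup_{x\in\mathbb R^2}\mathbf P^x\Big(\sup_{r\le t}|X_r-x|\ge C\sqrt{h/\delta}\Big)\le\tfrac12 .$$
By the strong Markov property, $\sqrt{\delta/h}\,\sup_{r\le t}|X_r-x|$ has uniform exponential tails. So all moments converge. Taking $h$ to be a large constant multiple of $\delta$ proves the last assertion. ∎

## 6. Proof of Theorem 3

Replace the torus by the cylinder $(\mathbb R/\mathbb Z)\times[0,\frac12]$. Extend $H$ oddly across the walls, and extend evenly all functions on which $L$ acts. The extended field $v$ is Lipschitz and divergence-free, and the reflected process is the folded planar process. Both $L$ and mollification preserve evenness. So (4), (5), Nash's bound, the maximum principle and the integrations by parts remain valid.

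The edges are now the open vertical segments $x_1\in\frac12\mathbb Z$. Consecutive cells share an edge, so (7) holds. We use only the first components of $\theta$ and $\Xi$. The walls play the role of the vertices in Section 5, since $\nabla H$ vanishes on them and $\Xi_1$ does not jump across them.

In Lemma 4 no blow-up is needed. In smooth charts up to the boundary, $|H|=|z_1|z_2^k$ at the corners and $|H|=z_2^k$ at other wall points. This gives the first case of (1) with $\gamma=1/k$.

The only step that needs a new argument is the last paragraph of Lemma 9, because $\{|H|<N_0\delta\}\setminus B$ now has unbounded components along the walls. Let $\mathcal K=B\cup\{|H|\ge N_0\delta\}$. We must show that from every point the process reaches $\mathcal K$ within a bounded distance with probability at least $c$.

Choose $r>0$ so that $g$ is monotone within distance $r$ of each wall. For $l$ large and $\delta$ small, $\mathcal K$ contains $\{r\le x_2\le\frac12-r\}$. A path that avoids $\mathcal K$ thus stays near one wall, say the lower one. If it moves horizontally by $1$, it crosses a line $x_1\in\mathbb Z$, say $x_1=0$.

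On the rectangle $\{|x_1|\le\frac14,\ 0\le x_2\le r\}$, consider
$$f=\cos(2\pi x_1)\cosh(2\pi x_2).$$
It is harmonic, satisfies the Neumann condition on the wall, and vanishes on the vertical sides. Moreover
$$v\cdot\nabla f=2\pi\sin^2(2\pi x_1)\,g'\cosh(2\pi x_2)+4\pi^2\cos^2(2\pi x_1)\,g\sinh(2\pi x_2)\ge0 .$$
So $f(X)$ is a submartingale in the rectangle. Starting from $x_1=0$, the process therefore leaves through the top, which lies in $\mathcal K$, with probability at least $1/\cosh(2\pi r)$. The upper wall is treated in the same way, using the lines $x_1\in\frac12+\mathbb Z$.

Together with (8), this proves Lemma 9 for rolls. The rest of Sections 3–5 then applies unchanged. ∎
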